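# Spectral stability implies nonlinear stability for inviscid ZND detonations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an overdriven Zeldovich–von Neumann–Döring (ZND) detonation of the one-dimensional reacting Euler equations is nonlinearly stable under small BV perturbations whenever it satisfies Erpenbeck's spectral condition. No smallness is assumed on the heat release, the reactant fraction or the shock strength. The perturbed entropy solution exists globally and converges locally, in the frame of its front, to a ZND wave. In particular, for any heat release and activation energy, all sufficiently overdriven detonations are nonlinearly stable.

## 1. Problem and results

In Lagrangian coordinates the reacting Euler equations are $W_t+F(W)_y=G(W)$, with
$$W=(U,z)=(v,u,E,z),\qquad F=(F_0(U),0)=(-u,p,pu,0),\qquad G=\phi(\Theta)z\,(\mathbf q,-1).$$
Here $\mathbf q=(0,0,q)$, $\Theta=(E-u^2/2)/c_v$, $p=(\gamma-1)c_v\Theta/v$ and $\gamma>1$. The sound speed is $c=\sqrt{\gamma p/v}$ and the entropy is $\mathcal S=c_v\log(pv^\gamma)$.

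A *ZND wave* is a travelling wave $\bar W(x)$, $x=y-st$, $s>0$. It equals $W_+=(U_+,1)$ for $x>0$, has a compressive gas-dynamical shock at $0$, is smooth for $x<0$, and tends to $W_-=(U_-,0)$ at $-\infty$. We make the standard assumptions:

- **Ignition.** The rate $\phi$ vanishes near $\Theta_+$. It is smooth and positive near the closure of $\{\bar\Theta(x):x<0\}$.
- **Overdrive.** $c(U_+)<s<\inf_{x<0}c(\bar U(x))$.

Put $A=DF(\bar W)-s$ and $[\bar W]=W_+-\bar W(0-)$. For $\operatorname{Re}\lambda>0$, the equation $\xi'A=\xi(\lambda-DG(\bar W))$ has a one-dimensional space of solutions decaying at $-\infty$. A nonzero such solution can be chosen analytic in $\lambda$, and it continues analytically to $\operatorname{Re}\lambda\ge0$. Erpenbeck's stability function [Er, Z1] is
$$D(\lambda)=\xi(0)\big(\lambda[\bar W]+G(\bar W(0-))\big).$$
The wave is *spectrally stable* if

**(D)** the only zero of $D$ in $\operatorname{Re}\lambda\ge0$ is a simple zero at $0$.

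We describe solutions in the frame $x=y-\int_0^t\sigma$ of their front. An *entropy solution* is a pair $(W,\sigma)$ satisfying, in distributions on $(0,\infty)\times\mathbb R$,
$$W_t+(F(W)-\sigma(t)W)_x=G(W),\qquad \mathcal S_t-\sigma\mathcal S_x\ge q\phi z/\Theta ,\tag{1.1}$$
and attaining its initial data in $L^1_{\rm loc}$. For a perturbation $w$ with reactant component $w^z$, put
$$\|w\|_{\mathcal X}=\|w\|_\infty+\operatorname{TV}w+\|w^z\|_{L^1(-\infty,0)}.$$

**Theorem 1.** *Assume (D). There are $\delta_0,K>0$ such that, whenever $\delta:=\|W_0-\bar W\|_{\mathcal X}\le\delta_0$, there is a global entropy solution with data $W_0$ and the following properties.*

*(a)* $\ \sup_{t\ge0}\|W(t)-\bar W\|_{\mathcal X}+\|\sigma-s\|_\infty+\operatorname{TV}_{[0,\infty)}\sigma\le K\delta$.

*(b) As $t\to\infty$, $\sigma(t)\to\sigma_\infty$ and $W(t)\to W_\infty$ in $L^1_{\rm loc}$. The limit is a ZND profile of speed $\sigma_\infty$, with upstream state near $W_+$.*

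*(c) If $W_0(\pm\infty)=W_\pm$, then $\sigma_\infty=s$ and $W_\infty=\bar W$.*

**Theorem 2.** *If $D$ has a zero with positive real part, then no constants $\delta_0,K$ make (a) true.*

So the criterion is sharp apart from the neutral case. For the Arrhenius rate $\phi=ke^{-E_a/\Theta}$ behind the shock, Zumbrun [Z1] proved (D) for small heat release, and for large overdrive with $q$ and $E_a$ fixed. This gives an unconditional result.

**Corollary 3.** *Fix any $\gamma>1$, $q,k>0$, $E_a\geq 0$ and $U_+$. Take the Arrhenius rate, cut off below an ignition temperature larger than $\Theta_+$. Then (a)–(c) hold for every overdriven ZND wave of sufficiently large speed.*

### Previous results

With viscosity, Texier and Zumbrun [TZ] proved that spectral stability implies nonlinear stability. For the inviscid model, Zumbrun's survey [Z2] records that there is "no corresponding nonlinear stability or bifurcation theory".

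Short-time existence of detonation fronts is proved in [CJLW]. Small smooth perturbations of ZND waves can form singularities [BW], so a global theory must allow new shocks. Faye and Rodrigues [FR] pass from spectral to nonlinear stability for balance laws, but for piecewise constant waves with a spectral gap.

The global BV results of Chen–Wagner [CW] and Chen–Xiao–Zhang [CXZ] assume that $\phi$ is bounded below, which excludes ZND waves. The strongest BV result with an ignition temperature that I know is due to Hu and Kuang [HK]. They prove global well-posedness of the piston problem near an *inert* shock, with $z\equiv0$. In their reacting cases the initial reactant is integrable and small in BV. See also [ZY] on the piston problem.

To my knowledge, Theorem 1 is the first global nonlinear stability theorem for the ZND profile itself in the inviscid reacting Euler equations. I make no claim about uniqueness, decay rates, Chapman–Jouguet waves or several dimensions.

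### Method

The starting point is the key idea of [CXZ], which builds on [CW]. One treats the downstream distance as the evolution variable. The reactant decays exponentially in that variable, so the waves produced by the reaction are summable, and the damping of reactant waves pays for their effect on the gas.

Here that idea bounds all waves by the acoustic waves that run back towards the shock. The resulting feedback loop is not small. We close it using (D), which expresses cancellation between waves, something a Glimm functional does not see. To make the cancellation occur in the approximations, we add *gates* to a front-tracking scheme, at which returning waves are briefly held and merged.

The concentrated sources in the scheme come from [AGG], and the simplified interactions from [Br]. The transversality argument in §4.3 is related to Dafermos's redistribution of damping [Da].

## 2. The linear problem

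Throughout, $C$ depends only on the equations and on $\bar W$.

Number the characteristic speeds $-c-\sigma,\ -\sigma,\ c-\sigma,\ -\sigma$ as $1,2,3,4$. Families 2 and 4 change only $v$ and only $z$, respectively, at fixed $u,p$. Let $r=(r_1,\dots,r_4)$ be the matrix of eigenvectors, with $r_1,r_3$ normalized by genuine nonlinearity. Behind the shock only family 3 moves to the right. Ahead of it all families move to the left.

Steady solutions solve $W'=X(W,\sigma):=(DF-\sigma)^{-1}G$. The field $X$ is $z$ times a smooth field, and its last component is $\phi z/\sigma$. Its flow $\Phi_\sigma^h$ preserves
$$P=F_0(U)-\sigma(U+\mathbf qz).$$
Behind the shock we work in a small neighbourhood of the closure of the profile, with $\sigma$ near $s$. There $(P,z)$ are coordinates, $\sigma\ge s/2$, and $\phi/\sigma\ge2\theta$ for some constant $\theta>0$. In particular $\bar z\le e^{2\theta x}$.

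Let $\mathcal H(W,\sigma)$ be the state behind a shock with speed $\sigma$ and upstream state $W$. Along the profile, let $a=\operatorname{diag}(a_i)$ consist of the reciprocals of the characteristic speeds. Define $B(x)$, $b(x)$ and $d$ by
$$\sum_iB_{ij}r_i=DX\,r_j-Dr_j\,X,\qquad b=-r^{-1}\partial_\sigma X,\qquad d=-r(\bar W(0-))^{-1}\partial_\sigma\mathcal H(W_+,s).$$
Then
$$|B_{ij}|+|b_i|\le Ce^{2\theta x}\quad(j\le3),\qquad |B_{i4}|\le C,\qquad B_{44}=\phi/s\ge2\theta.\tag{2.1}$$

Let $S$ be the perturbation of $\sigma$, and take no perturbation upstream. The linearization of (1.1) is
$$w_t+(Aw)_x-DG\,w=S\bar W'\quad(x<0),\qquad Aw(t,0-)=-S[\bar W].\tag{2.2}$$
Equivalently, $w_x+A^{-1}w_t=DX\,w+S\,\partial_\sigma X$ and $w(t,0-)=S\,\partial_\sigma\mathcal H$. With $w=-rJ$, this is the case $f=g=0$ of
$$J_x+aJ_t=BJ+bS+f,\qquad J(t,0)=dS+g.\tag{2.3}$$

Along the Hugoniot curve,
$$p=\frac{2\sigma^2v_+-(\gamma-1)p_+}{\gamma+1},\qquad u=u_++\frac{2(\sigma v_+-\gamma p_+/\sigma)}{\gamma+1}.$$
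Both increase with $\sigma$. The $r_3$-component of a variation is a nonzero multiple of $\mathrm dp+c\,\mathrm du$. Hence $d_3\ne0$.

Thus $J_3(t,0)$ determines $S$ and the other boundary values. The usual energy estimate, with a large weight on $J_3$, gives *forward uniqueness* for (2.3). This holds on $(-R,0)$ with $J_3(\cdot,-R)$ prescribed, and for bounded solutions on $x<0$.

For given $S$ we can also solve (2.3) sideways. With $L_i(x)=\int_x^0a_i$,
$$J_i(t,x)=J_i(t+L_i(x),0)-\int_x^0(BJ+bS+f)_i\big(t+L_i(x)-L_i(x'),x'\big)\,dx'.\tag{2.4}$$
Write $\|\cdot\|$ for the $L^1$ norm or the total mass, and put
$$\|J\|_x=\sum_{i\le3}\|J_i(\cdot,x)\|+e^{-\theta x}\|J_4(\cdot,x)\|.$$
Use an integrating factor for $B_{44}$, which damps as $x$ decreases. By (2.1), all other coefficients are $O(e^{\theta x})$ in this norm. Gronwall's inequality gives
$$\sup_{-R\le x\le0}\|J\|_x\le C\|S\|+C_R(\|f\|+\|g\|),\tag{2.5}$$
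with $C$ independent of $R$.

Let $\mathcal G(\cdot,x)$ be the measure-valued sideways solution with $S$ the unit mass at $t=0$ and $f=g=0$. It is supported in $t\ge-L_3(x)$. So $\nu_x=\mathcal G_3(\cdot-L_3(x),x)$ is a measure on $[0,\infty)$.

**Lemma 4.** *As $x\to-\infty$, $\nu_x$ converges in total variation to a measure $\nu$, which is a nonzero atom at $0$ plus an $L^1$ function. With a suitable normalization of $\xi$, its Laplace transform satisfies*
$$D(\lambda)=\lambda\hat\nu(\lambda)/a_3(-\infty),\qquad\operatorname{Re}\lambda\ge0.$$

*Proof.* By (2.1), (2.4) and (2.5), $\|\nu_x-\nu_{x'}\|\le Ce^{\theta x}$ for $x'<x$. This gives convergence.

For fixed $x$, expand (2.4) in its Neumann series. Each term is an integral, over break points $x<x_n<\dots<x_1<0$, of Dirac masses at the arrival time of a broken characteristic. Suppose the path starts from the source $bS$ at $x_1$, or changes speed at some $x_m$. Then the arrival time has nonzero derivative in that variable, so the term is absolutely continuous. The remaining paths stay in family 3. They contribute an atom at $0$ of mass $d_3\exp(-\int_x^0B_{33})$, which has a nonzero limit.

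The function $\hat w=-r\hat{\mathcal G}$ solves
$$\lambda\hat w+(A\hat w)'-DG\,\hat w=\bar W',\qquad A\hat w(0)=-[\bar W].$$
Since $A\bar W'=G(\bar W)$, the function $\lambda\hat w-\bar W'$ solves the homogeneous equation. Hence $\xi A(\lambda\hat w-\bar W')$ is constant in $x$. At $x=0$ it equals $-D(\lambda)$.

The coefficients converge exponentially at $-\infty$, and only the last column of $DG(W_-)$ is nonzero. So we may normalize $\xi$ by $e^{\lambda L_3}\xi\to\xi_-$, where $\xi_-r_j(W_-)=\delta_{3j}$ for $j\le3$. The vector $e^{-\lambda L_3}\hat{\mathcal G}$ is bounded. Its third component tends to $\hat\nu$ and its fourth to $0$. The constant therefore also equals $-\lambda\hat\nu/a_3(-\infty)$. ∎

**Proposition 5.** *Assume (D). There is $R_0$ such that the following holds for $R\ge R_0$. Let $(J,S)$ solve (2.3) on $\{t<T\}\times(-R,0)$ and vanish for $t<0$. Suppose $J,S,g$ are integrable in $t$, and $f$ is a finite measure in $x$ with values in $L^1(dt)$. Then, with all norms taken over $t<T$,*
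$$\sup_x\|J\|_x+\|S\|\le C\|J_3(\cdot,-R)\|+C_R(\|f\|+\|g\|).$$
*The constants are independent of $T$, and $C$ is independent of $R$.*

*Proof.* The Paley–Wiener theorem [GLS, Ch. 2] concerns a nonzero atom at $0$ plus an $L^1(0,\infty)$ function. If its Laplace transform has no zero in $\operatorname{Re}\lambda\ge0$, it has a convolution inverse of the same form. By (D) and Lemma 4 this applies to $\nu$. By a Neumann series, $\nu_{-R}$ has an inverse supported in $[0,\infty)$, with norm bounded uniformly for $R\geq R_0$.

Extend $f$, $g$ and $J_3(\cdot,-R)$ by zero for $t>T$. Let $J^0$ be the sideways solution with these $f,g$ and with $S=0$. Solve
$$\mathcal G_3(\cdot,-R)*S'=J_3(\cdot,-R)-J^0_3(\cdot,-R)$$
for $S'$, and put $J'=J^0+\mathcal G*S'$. By (2.5), the pair $(J',S')$ obeys the stated bound. It vanishes for very negative $t$ and solves the same boundary problem as $(J,S)$. By forward uniqueness the two agree for $t<T$. ∎

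## 3. The scheme

Fix an integer $R\ge R_0$ and $\ell\in\{1/2,1/3,\dots\}$, both to be chosen in §4. For an integer $N>R$ put
$$\varepsilon=\ell/N,\qquad h=\ell/N^2.$$

### 3.1 Construction

At each time the approximation consists of a speed $\sigma$ and a finite ordered list of objects in $x>-N$, separated by constant states. Several objects may share a position. Write $W_l,W_r$ for the states on the two sides of an object. The objects are:

- the *shock*, at $0$, with $W_l=\mathcal H(W_r,\sigma)$;
- *nodes*, at $x_k=-(k-\frac12)h$ for $k\ge1$, with $W_r=\Phi^h_\sigma(W_l)$;
- *gates*, at $-R+n\ell$ for $0\le n<R/\ell$, with $W_l=W_r$;
- *fronts*, which are weak 1-waves, contacts or 3-waves;
- *defects*, which are small stationary jumps, of strength $|W_r-W_l|$.

A front has a strength vector $\alpha\in\mathbb R^4$, with $|\alpha|=\sum|\alpha_i|$. For an acoustic front, $\alpha_1$ or $\alpha_3$ is the jump in characteristic speed. For a contact, $(\alpha_2,\alpha_4)$ is the jump in $(v,z)$. Shocks and contacts move at their exact speeds. Rarefaction fronts move at the mean of the adjacent characteristic speeds. Fronts of strength zero are kept.

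We use three Riemann problems, each solvable by the implicit function theorem.

- The ordinary one has a 1-wave, a contact and a 3-wave.
- The one at a node has a 1-wave, a contact, the node and a 3-wave.
- The one at the shock has a 1-wave, a contact and the shock with a new speed. This uses $d_3\ne0$.

New rarefactions are split into fronts of strength at most $h$.

Let $\bar W^h$ equal $\bar W(-kh)$ on $(x_{k+1},x_k)$, $\bar W(0-)$ on $(x_1,0)$, and $W_+$ for $x>0$. Sample $W_0$ in the same way for $x<0$. For $x>0$ sample it with mesh $h$, and take it constant beyond $N$. Solve the Riemann problem at the shock, then all the others. Since $X$ is $z$ times a smooth field, the waves at node $k$ have strength at most
$$C\,|\text{jump of the sampled }W_0-\bar W|+Ch\big(\delta e^{2\theta x_k}+|z_0-\bar z|(-kh)\big).$$
So the total initial strength is at most $C\delta$.

Two neighbours in the list collide when they share a position and the left one is faster. Simultaneous events are processed one at a time, by the following rules.

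1. Fronts of different kinds exchange places and keep their strengths. Fronts of the same acoustic family merge, and their strengths add. The mismatch becomes a defect on their left. For strengths $\alpha,\beta$ it is $O(|\alpha||\beta|)$, and it is zero when two rarefactions merge.
2. A front $\alpha$ crosses a defect of strength $|\beta|$ and keeps its strength. The defect changes by $O(|\alpha||\beta|)$.
3. When a front reaches a node, solve the Riemann problem there. The transmitted wave is not split, and counts as the same front.
4. When a front reaches the shock, solve the Riemann problem there. Then solve the Riemann problem at every node with the new $\sigma$, and update all speeds.
5. A 3-front reaching a gate stops immediately to its left. Later 3-fronts merge with it by rule 1. Other fronts pass through gates.
6. At each time $m\varepsilon$, replace all existing defects by their Riemann solutions. Then release the front held at each gate, splitting it if it is a rarefaction.

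Fronts reaching $-N$ are deleted. Defects carry no jump in $z$. Two contacts never collide, and neither do two moving rarefactions of the same family.

While the states remain near the profile, events do not accumulate. To see this, take a time interval of length $c_0h$, with $c_0$ small, that has no release time in its interior. In it a front meets a node or the shock at most once, and a front born at one of these meets none. So rules 3 and 4 are used finitely often. The other collisions create no fronts, and each pair of objects crosses at most once.

### 3.2 Production

Stop the scheme after any event, at a time $T_*\le T$. Let the *production* $M$ be the sum of the initial strengths, the strengths of all new fronts and defects, and the absolute changes of strength in rules 2 and 3. Merging and splitting do not count. Put
$$\eta=\delta+h+M,$$
and assume that $\eta$ is small.

The total strength present at any time is at most $M$. Each family moves monotonically. So the total $i$-strength that ever passes a given place is at most the $i$-production on the side from which that family comes.

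Call two fronts or defects on the same side of the shock *approaching* in either of two cases: the left one is of a faster kind, or they belong to one acoustic family and one is a shock. Held fronts count as 3-fronts. Let $Q=\sum|\alpha||\beta|$ over approaching pairs.

A collision of an approaching pair lowers $Q$ by $|\alpha||\beta|$. A production of size $m$ raises $Q$ by at most $mM$. So the sum of $|\alpha||\beta|$ over these collisions is at most $M^2$. Therefore
$$\text{the production by rules 1, 2 and 6 is at most }CM^2.\tag{3.1}$$

**Lemma 6.** *Up to the stopping event,*
$$|\sigma-s|+\operatorname{TV}\sigma+\|W-\bar W^h\|_{\mathcal X}+\sum_kh\,|z-\bar z^h|(x_k\pm)\le C\eta,\tag{3.2}$$
$$|z(t,x)|\le Ce^{2\theta x}+C\delta e^{-\theta st}\qquad(x<0).\tag{3.3}$$

*Proof.* A front $\alpha$ reaching the shock changes $\sigma$ by $O(|\alpha|)$, and the state at $+\infty$ never changes. This proves (3.2) for $\sigma$ and for $x>0$. It also gives $|W(0-)-\bar W(0-)|\le C\eta$. Since $P$ does not jump at nodes, $\sup|P-\bar P|+\operatorname{TV}P\le C\eta$ on $x<0$.

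At a node, $z(x_k-)=e^{-h\phi_k}z(x_k+)$, where $\phi_k\in[2\theta,C]$ is a Lipschitz function of $(P,z,\sigma)$. So $\tilde z=z-\bar z^h$ satisfies
$$|\tilde z(x_k-)-e^{-h\phi_k}\tilde z(x_k+)|\le Che^{2\theta x_k}\big(\eta+|\tilde z(x_k+)|\big).$$
Its other jumps total at most $M$. Gronwall's inequality gives $\sup|\tilde z|\le C\eta$. Summing the recursion bounds $\sum h|\tilde z(x_k\pm)|$, and then $\operatorname{TV}\tilde z$, by $C\eta$. Since $W$ is a smooth function of $(P,z,\sigma)$ and $\operatorname{TV}\bar z\le1$, (3.2) follows.

Every state, including one on an interval of length zero, inherits its value of $z$ along a particle path $\dot x=-\sigma$. This value changes only at nodes, where it is multiplied by a factor in $(0,e^{-2\theta h}]$. A path from the shock gives $|z|\le Ce^{2\theta x}$. A path from $t=0$ starts with $|z|\le\bar z^h+\delta$ and has length at least $st/2$. This proves (3.3). ∎

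### 3.3 Local estimates

Let a front $\alpha$ reach node $k$, let $z$ be the reactant value there, and let $\alpha'$ be the vector of outgoing strengths. Then
$$|\alpha'-\alpha|\le Ch(|\alpha_4|+|z||\alpha|),\qquad|\alpha_4'|\le e^{-2\theta h}|\alpha_4|+Ch|z||\alpha|,\tag{3.4}$$
$$\alpha'-\alpha=\pm hB(x_k)\alpha+O(h\eta|\alpha|).\tag{3.5}$$
The sign is that of the front's velocity.

Indeed, the wave curves are $C^{2,1}$, and $\alpha'-\alpha$ vanishes when $h=0$, when $\alpha=0$, and when $z=\alpha_4=0$. This gives the first bound. The second follows by comparing the relation $z(x_k-)=e^{-h\phi_k}z(x_k+)$ before and after the event, since $\phi_k$ changes by $O(|\alpha|)$. Finally, the term of order $h\alpha$ is the commutator of $X$ with the wave curve. Together with (3.2), this gives (3.5).

In the same way, a change $[\sigma]$ of speed produces at node $k$ waves satisfying
$$|\alpha'|\le Ch|z|\,|[\sigma]|,\qquad\alpha'=hb(x_k)[\sigma]+O(h\eta|[\sigma]|).\tag{3.6}$$
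When a 3-front reaches the shock from the left, linearizing the Riemann problem gives
$$(-\alpha_1',-\alpha_2',\alpha_3,-\alpha_4')=d\,[\sigma]+O(\eta|\alpha_3|),\qquad\alpha'_4=0.\tag{3.7}$$

## 4. The main estimate

**Proposition 7.** *Assume (D). One can choose $R,\ell,\eta_0,K_0$, independent of $T$ and $N$, so that $\eta\le\eta_0$ implies $M\le K_0\delta+o(1)$. Here $o(1)\to0$ as $N\to\infty$ for fixed $T$, uniformly in the stopping event.*

The proof uses a further parameter $\tau\in(0,1)$. We write $\mathcal E$ for any quantity bounded by
$$C_*(\delta+\eta M)+o(1),$$
where $C_*$ may depend on $R,\ell,\tau$ but not on $T,N$. Plain constants $C$ remain independent of $R,\ell,\tau$.

The initial strengths, the production in (3.1), and the total strength reaching the shock from the right are all $\mathcal E$.

### 4.1 Reduction to the returning waves

Let $Y_i^k$ be the sum of $|\alpha_i|$ over all arrivals at node $k$, and let $Y^k=\sum_iY^k_i$. Let $Y^0=Y_3^0$ be the total strength reaching the shock from the left. Put
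$$Y_\sigma=\sum|[\sigma]|,\qquad Z_k=Y_\sigma+\max_{m\le k}Y^m\le CM,\qquad Y_*=\max_{k\ge0}Y_3^k.$$
Let $\Pi_k$ be the production at node $k$. Below, $e_k$ and $e_k'$ denote nonnegative sequences.

By (3.2), (3.3), (3.4) and (3.6),
$$\Pi_k\le Ch\big(Y_4^k+e^{2\theta x_k}Z_k\big)+e_k,\qquad Y_4^{k+1}\le e^{-2\theta h}Y_4^k+Che^{2\theta x_k}Z_k+e_k,$$
with $\sum e_k\le\mathcal E$. Also $Y_4^1\le\mathcal E$, by (3.7).

We check that the excess of $|z|$ over $Ce^{2\theta x}$ fits into $e_k$. For changes of $\sigma$ it contributes at most $C\eta Y_\sigma$, by (3.2). For arrivals, the strength arriving at all nodes during a time $c_0h$ is at most $M$. So by (3.3) the contribution is at most $C\sum_{m\ge0}hM\delta e^{-\theta smc_0h}\le C\delta M$.

Solving the recursion gives $Y_4^k\le C|x_k|e^{2\theta x_k}Z_k+e_k'$, with $\sum he'_k\le\mathcal E$. After enlarging $e_k$,
$$\Pi_k\le Che^{\theta x_k}Z_k+e_k,\qquad\sum e_k\le\mathcal E.\tag{4.1}$$

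Both $Y_\sigma$ and the production at the shock are at most $CY_*+\mathcal E$. Left-moving waves arriving at node $k$ were produced to its right. Hence
$$Z_k\le CY_*+\mathcal E+C\sum_{1\le m<k}he^{\theta x_m}Z_m.$$
Gronwall's inequality gives $Z_k\le CY_*+\mathcal E$. Summing (4.1),
$$M\le CY_*+\mathcal E.\tag{4.2}$$
Summing it only over $x_k<-R$ shows that
$$\text{the total 3-strength produced in }x\le-R\text{ is at most }Ce^{-\theta R}M+\mathcal E.\tag{4.3}$$

### 4.2 Low frequencies

On $\mathbb R\times(-R,0)$ define the vector measures
$$\mu=\sum_{\rm fronts}\alpha\,\delta_{x(t)}\,dt,\qquad j=\sum_{\rm fronts}\alpha\,\dot x\,\delta_{x(t)}\,dt,$$
taken to be zero outside $0\le t\le T_*$. Then $j=j(x)\,dx$, where $j(x)=\sum\pm\alpha\,\delta_t$ records the crossings of $x$. We have $\|j(x)\|\le M$. At nodes we use $j(x_k+)$.

Put $S=\sum[\sigma]\delta_t$ and $m_h=\sum h\delta_{x_k}$. We claim that
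$$\mu_t+j_x=(Bj+bS)m_h+\iota+\iota_*,\qquad\mu=aj+\mu',\qquad\|\iota\|+\|\mu'\|\le\mathcal E,\tag{4.4}$$
where $\iota_*$ is supported on $t=T_*$.

Rules 1, 2 and 5, and splitting, conserve signed strength. So $\mu_t+j_x$ consists of the signed production of fronts and their removal at $T_*$. In particular its mass is at most $2M$. The production at nodes is given by (3.5) and (3.6), with remainders totalling $CR\eta M$. Replacing the signed arrivals at node $k$ by $j(x_k+)$ costs $ChM$ in total. All other production is $\mathcal E$.

A moving $i$-front has $a_i\dot x=1+O(\eta)$, and a front is held for a time at most $\varepsilon$ at each gate. So $\|\mu'\|\le CR\eta M+\varepsilon MR/\ell$. This proves (4.4).

Likewise, by (3.7), $\|j(0-)-dS\|\le\mathcal E$ on $t<T_*$.

Fix a smooth probability density $\rho$ supported in $(0,\tau)$. Convolving in time, put $J=\rho*j$, $J_0=\rho*S$ and $\Xi=BJ+bJ_0$. For $t<T_*$,
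$$J_x+aJ_t=\Xi\,m_h+\rho*\iota-\rho'*\mu'.$$
The last two terms have mass $\mathcal E$.

Let $\pi_h$ be the sawtooth function with $\pi_h'=m_h-dx$ and $\pi_h(0)=\pi_h(-R)=0$. Then $|\pi_h|\le h$. The masses of $\Xi,\Xi_t,\Xi_x$ are at most $C_*M$. Therefore the pair $(J-\pi_h\Xi,\,J_0)$ solves (2.3) with $\|f\|+\|g\|\le\mathcal E$. Proposition 5 and (4.3) give, with norms over $t<T_*$,
$$\sup_x\|J\|_x+\|J_0\|\le Ce^{-\theta R}M+\mathcal E.\tag{4.5}$$

### 4.3 Cancellation at the gates

Let $I_n=(-R+(n-1)\ell,\,-R+n\ell)$. Let $\Gamma_n$ be the total absolute strength released at the gate $-R+n\ell$. By (4.3) and (4.1),
$$\Gamma_0\le Ce^{-\theta R}M+\mathcal E,\qquad Y_3^k\le\Gamma_{n-1}+C\ell M+\mathcal E\quad(x_k\in I_n).\tag{4.6}$$
The second bound also holds for $Y_3^0$, with $n=R/\ell$.

Fix $1\le n<R/\ell$. The front released at the right end of $I_n$ at time $m\varepsilon$ carries the *signed* sum of everything that merged into it. Some of these 3-fronts were born at nodes of $I_n$, from an arrival of another family or from a change of $\sigma$. Let $\beta_{n,m}$ be the sum of their main terms in (3.5) and (3.6). Estimating all other contributions in absolute value,
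$$\Gamma_n\le\Gamma_{n-1}+\sum_m|\beta_{n,m}|+C\sum_{x_k\in I_n}he^{2\theta x_k}Y_3^k+\mathcal E.\tag{4.7}$$

**Lemma 8.** $\ \sum_{n,m}|\beta_{n,m}|\le C\big(e^{-\theta R}+R\tau/\ell\big)M+\mathcal E$.

*Proof.* Treat changes of $\sigma$ as a family numbered $0$, with $j_0(x)=S$, $a_0=0$ and $B_{30}=b_3$. Let $i$ range over $\{0,1,2,4\}$. Then $a_3-a_i\ge1/C$.

*Step 1: separating curves.* For each release time $m\varepsilon$, start immediately to the left of the held front, or of the gate if no front is held. Move backwards in time across $I_n$ at the local 3-characteristic speed. Whenever this would cross a 3-front, follow that front instead, staying on the same side of it. In $t<0$ use the speed $1/a_3(x)$. Curves that meet with no front between them continue together.

This gives ordered Lipschitz graphs $t=t_m(x)$ that no 3-front crosses. Let $t_0$ be the graph of slope $a_3$ that ends at the gate at time $0$. The fronts that merge into the $m$-th release are exactly those between $t_{m-1}$ and $t_m$. A 3-wave born at a node by rule 3 or 4 has strength $O(h\eta)<h$, so it is a single front.

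Put $\omega_m=t_m'-a_3$. For almost every $x$,
$$\sup_m|\omega_m(x)|+\sum_m|\omega_m(x)-\omega_{m-1}(x)|\le C\eta.\tag{4.8}$$
The supremum is bounded by (3.2). For the sum, list chronologically the 3-characteristic speeds seen at $x$. Insert the speeds of the 3-fronts crossing $x$, each of which lies between its neighbours in the list. This sequence has variation at most $CM$. The numbers $1/t_m'(x)$ with $t_m(x)>0$ are taken from it in order, and $\omega_m=0$ where $t_m<0$. This proves (4.8).

*Step 2: from sums to integrals.* Put $V_i(t,x)=j_i(x)((-\infty,t])$. Write $[V]_m=V(t_m(x),x)-V(t_{m-1}(x),x)$.

Along a curve $t_m$, the signed $i$-flux that has already passed the current point has variation at most $CM$. For $i=0$ this is the variation of $\sigma$. For $i\ne0$ the flux changes only when the curve crosses an $i$-front, which it does at most once for each front, or passes a place of earlier $i$-production.

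The sum over nodes defining $\beta_{n,m}$ is thus a difference of Riemann sums of BV functions. Hence
$$\beta_{n,m}=\sum_i\int_{I_n}B_{3i}\,[V_i]_m\,dx+O(h).$$
There are $O(RT/(\ell\varepsilon))$ pairs $(n,m)$, and $h/\varepsilon=1/N$. So the errors total $o(1)$.

*Step 3: the smooth part.* Split $V_i=\rho*V_i+H_i$. We have $\partial_t(\rho*V_i)=J_i$, and the strips between the curves are disjoint and lie in $t\le T_*$. By (2.1) and (4.5), the first part contributes in total at most
$$\sum_i\int_{-R}^0|B_{3i}|\,\|J_i(\cdot,x)\|\,dx\le Ce^{-\theta R}M+\mathcal E.$$
For $i=4$ this uses the weight in $\|J\|_x$.

*Step 4: the oscillating part.* We have $H_i=\kappa*j_i$, where $\kappa=\mathbf 1_{[0,\infty)}-\rho*\mathbf 1_{[0,\infty)}$. Since $\|\kappa\|\le\tau$ and $\|\kappa'\|\le2$,
$$\|H_i(\cdot,x)\|\le C\tau M,\qquad\sup_t|H_i|+\operatorname{TV}_tH_i\le CM.\tag{4.9}$$
By (4.4), for $i\neq0$,
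$$\varrho_i:=\partial_xH_i+a_i\partial_tH_i=\kappa*(\mu_t+j_x)_i-\kappa'*\mu_i',\qquad\|\varrho_i\|\le C\tau M+\mathcal E.$$
For $i=0$ we have $\varrho_0=0$.

The function $H_i$ is BV. Its jumps lie on $i$-fronts and on vertical or horizontal lines, all transversal to the curves $t_m$. Put $\zeta=B_{3i}/(a_3-a_i)$, so that $|\zeta|+|\zeta'|\le C$. Integrate $\partial_x(\zeta H_i)+\partial_t(a_i\zeta H_i)$ over the strip $\Omega_m$ between $t_{m-1}$ and $t_m$. The Gauss–Green formula gives
$$\int_{I_n}B_{3i}[H_i]_m\,dx=\Big[\zeta\int_{t_{m-1}}^{t_m}H_i\,dt\Big]_{\partial I_n}-\int_{I_n}\zeta\,[\omega H_i]_m\,dx-\iint_{\Omega_m}(\zeta'H_i+\zeta\varrho_i),$$
where $[\omega H_i]_m=\omega_mH_i(t_m,x)-\omega_{m-1}H_i(t_{m-1},x)$.

Sum the absolute values over $m$. By (4.9), the first and last terms give $C\tau M+\mathcal E$. By (4.8) and (4.9), $\sum_m|[\omega H_i]_m|\le C\eta M$, so the middle term gives $\mathcal E$. Summing over the at most $R/\ell$ intervals $I_n$ proves the lemma. ∎

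### 4.4 Proof of Proposition 7

Insert (4.6) into (4.7). The coefficient of $\Gamma_{n-1}$ is at most $1+C\ell e^{2\theta(-R+n\ell)}$. The product of these factors is bounded independently of $R$ and $\ell$. Lemma 8, (4.6) and (4.3) therefore bound $Y_*$, and (4.2) gives
$$M\le C\big(e^{-\theta R}+\ell+R\tau/\ell\big)M+C_*(\delta+\eta M)+o(1).$$
Choose $R$ large, then $\ell$ small, then $\tau$ small, so that the first coefficient is at most $1/4$. This fixes $C_*$. Then choose $\eta_0$ with $C_*\eta_0\le1/4$. We obtain $M\le2C_*\delta+o(1)$. ∎

## 5. Proofs of the theorems

### Theorem 1(a)

Initially $M\le C\delta$, and one event multiplies $M$ by at most a constant $C_1$. Choose $\delta_0$ so that $(1+C+C_1K_0)\delta_0<\eta_0/2$. Fix $T$ and take $N$ large. By induction over events, using Proposition 7 and Lemma 6, the scheme continues to time $T$ with $M\le K_0\delta+o(1)$.

The approximations are bounded in BV in $x$, and are uniformly Lipschitz in $t$ with values in $L^1$. Their speeds $\sigma$ are bounded in BV. Helly's theorem and a diagonal argument in $T$ give a limit $(W,\sigma)$ with data $W_0$. It satisfies (a), by (3.2) and lower semicontinuity. It also satisfies (3.3).

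It remains to check (1.1).

- The main shock, moving weak shocks and contacts satisfy the jump and entropy conditions exactly.
- A moving rarefaction front starts with strength at most $h$. It grows by a factor at most $1+Ch$ at each node, and does not grow by merging. So its strength is at most $Ce^{CT}h$. The Rankine–Hugoniot errors are quadratic in the strengths, and total $O(Te^{CT}hM)$. Entropy does not jump across these fronts.
- Defects and held fronts last a time at most $\varepsilon$. They contribute $O(\varepsilon MR/\ell)$.
- At a node, the jumps of $F-\sigma W$ and of $-\sigma\mathcal S$ are $hG(W)+O(h^2)$ and $hq\phi z/\Theta+O(h^2)$. By the BV bound, these Riemann sums converge to the right sides of (1.1).

So the limit is an entropy solution.

### Theorem 1(b)

The speed $\sigma$ converges because it has finite variation. At almost every fixed $x$, the approximation changes only when a front passes, so its variation in time is at most $CM$. Hence
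$$|W_t|\big((0,\infty)\times(-n,n)\big)\le Cn\,K_0\delta\qquad\text{for every }n.$$
So $W(t)$ converges in $L^1_{\rm loc}$ to a steady weak solution $W_\infty$ of speed $\sigma_\infty$, within $K\delta$ of $\bar W$.

The flux $F(W_\infty)-\sigma_\infty W_\infty$ is Lipschitz in $x$, and it determines $W_\infty$ locally on each side of $0$. Thus $W_\infty$ is constant for $x>0$, satisfies the jump condition at $0$, and solves $W'=X(W,\sigma_\infty)$ for $x<0$. It is a ZND profile.

### Theorem 1(c)

We use the scaling method of Chen and Frid, and the following theorem [CF, CFL]. For the inert polytropic Euler equations, a bounded $BV_{\rm loc}$ entropy solution with Riemann data, taking values in a compact set of physical states, is the classical Riemann solution.

Along a subsequence, $W(nt,nx)$ converges to a $BV_{\rm loc}$ function $W^*$ with Riemann data $(W_-,W_+)$. By (3.3), $z^*=0$ for $x<0$, and the rescaled source tends to zero there. So in each quadrant $W^*$ is an inert entropy solution, in the frame of speed $\sigma_\infty$.

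The quantity $U+\mathbf qz$ is conserved, with flux $P$. Test this law on $\{x<x_0\}$ with functions $\psi(t/n,x/n)$, and average over $x_0\in(-1,0)$. By (b), the trace of the flux of $W^*$ at $0-$ is the constant value of $P$ on $W_\infty$. Hence $U^*(t,0-)=U_\infty(-\infty)=:U_b$. The same argument on $x>0$, where $G=0$, gives $W^*(t,0+)=W_\infty(+\infty)=:W_a$.

Extend $W^*|_{x>0}$ by the constant $W_a$ to $x<0$. This is an entropy solution with Riemann data $(W_a,W_+)$, so it is the classical one; the component $z$ is simply transported. All its waves have negative speed, yet it is constant on $x<0$. Hence $W_a=W_+$. Consequently $U_b=U_b(\sigma_\infty)$, where the smooth function $U_b(\sigma)$ is defined near $s$ by
$$F_0(U_b)-\sigma U_b=F_0(U_+)-\sigma(U_++\mathbf q),\qquad U_b(s)=U_-.$$

Likewise, extend $U^*|_{x<0}$ by the constant $U_b$ to $x>0$. This is the classical solution of the Riemann problem $(U_-,U_b)$. It is constant on $x>0$, so it has no 3-wave.

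The derivative of the profile with respect to its speed is the function $\hat w$ of Lemma 4 at $\lambda=0$. Differentiating the first integral $P$ shows that $\hat w(-\infty)=(U_b'(s),0)$. The $r_3$-component of this vector is $-\hat\nu(0)$, which is nonzero by (D). So the 3-wave has strength
$$-\hat\nu(0)(\sigma_\infty-s)+O(|\sigma_\infty-s|^2).$$
After decreasing $\delta_0$, this vanishes only if $\sigma_\infty=s$. Then $W_\infty=\bar W$. ∎

### Theorem 2

Let $D(\lambda)=0$ with $\operatorname{Re}\lambda>0$. By the proof of Lemma 4, the homogeneous solution $\lambda\hat w-\bar W'$ is annihilated by $\xi A$. It therefore lies in the three-dimensional space of solutions that decay exponentially at $-\infty$. So $\hat w$, extended by zero to $x>0$, has finite $\mathcal X$-norm.

Suppose that (a) held for solutions $(W^n,\sigma^n)$ with data $\bar W+n^{-1}\operatorname{Re}\hat w$. Then $n(W^n-\bar W)$ would be bounded in $L^\infty_t\mathcal X$, and $n(\sigma^n-s)$ in $L^\infty$. The nonlinear remainders in the flux and source are $O(n^{-2})$ uniformly. So a weak-$*$ limit $(w,S)$ solves the linearization of (1.1) on the whole line.

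It vanishes for $x>0$, where the data vanish and all speeds are negative. Hence it solves (2.2) with data $\operatorname{Re}\hat w$. By forward uniqueness $S=\operatorname{Re}e^{\lambda t}$, which is unbounded. This is a contradiction. ∎
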